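\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\real}{\mathbb{R}}
\newcommand{\tor}{\mathbb{T}}
\newcommand{\half}{\Omega_{\mathrm{half}}}
\newcommand{\ext}{\Omega_{\mathrm{ext}}}
\newcommand{\slice}{\mathcal{S}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title{Isolated systems seen from afar}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C50 (primary), 53C23, 53C27, 83C05}
\keywords{Lorentzian geometry, general relativity, blow-down, cosmological time, null distance, positive mass theorem}

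\begin{document}

\begin{abstract}
Large solutions of the Einstein equations can develop singularities of unknown type. We prove that an asymptotically flat, globally hyperbolic spacetime satisfying the dominant and strong energy conditions nevertheless has a unique blow-down. Outside a set of small relative volume, the future of its asymptotic end converges either to the future half of Minkowski space or to the exterior of a light cone. The first case occurs precisely when some observer ages linearly in cosmological time. No smallness, symmetry, curvature bound or foliation is assumed. The proof applies Witten's argument to Wick rotations of the spacetime itself.
\end{abstract}

\maketitle

\section{Introduction}

The final state conjecture predicts that a generic asymptotically flat vacuum spacetime settles down to finitely many receding black holes and outgoing radiation (see Penrose~\cite{Pen}). The known results are perturbative. They begin with the stability of Minkowski space, proved by Christodoulou and Klainerman~\cite{CK}, and now include slowly rotating Kerr black holes~\cite{KlSz}. For large data one controls a neighborhood of spatial infinity~\cite{COM,KlNi}. In the future of the strong-field region the curvature may blow up, and no preferred foliation is known to persist.

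The conjecture has a crude consequence: on scales much larger than its mass, a spacetime should look flat. To make this precise one studies the \emph{blow-down}, the limit of the metrics $\Lambda^{-2}g$ as $\Lambda\to\infty$. For spatially compact spacetimes this was done by Anderson~\cite{And} and Lott~\cite{Lott}, assuming a constant mean curvature foliation and curvature bounds.

Since the rescaled masses tend to zero, our problem is an instance of a question recorded by Sormani~\cite{Sor} in connection with a suggestion of Yau: in what sense is a black hole spacetime of small mass close to Minkowski space? Such questions motivated the null distance of Sormani and Vega~\cite{SoVe}. Burtscher and Garc\'ia-Heveling~\cite{BGH} showed that the null distance of a regular cosmological time function~\cite{AGH} encodes causality globally. Sakovich and Sormani~\cite[Conj.~6.29]{SaSo} conjectured that developments of time-symmetric data approaching Euclidean space converge to Minkowski space. The stability theorems of Dong and Song~\cite{DoSo}, Wang and Zhang~\cite{WaZh}, and Bryden, Khuri and Sormani~\cite{BKS} concern a single slice and do not control its development.

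We determine the blow-down for the following class of spacetimes. The signature is $(-,+,\ldots,+)$, the Minkowski metric is $g_0$, and $G$ is the Einstein tensor.

\begin{defn}\label{def:iso}
An \emph{isolated system} is a smooth globally hyperbolic spacetime $(M,g)$ of dimension $n+1\geq4$, with a smooth spacelike Cauchy hypersurface $\Sigma$, that has the following properties.
\begin{enumerate}
\item $\Sigma$ is spin, and its metric $h$ is complete. It has an end with coordinates $y$ in which
\[
h=\delta+O_2(r^{-\varrho}),\qquad k=O_1(r^{-1-\varrho}),\qquad r=|y|,\quad \varrho>\tfrac{n-2}{2}.
\]
Here $e_0$ is the future unit normal and $k=\nabla e_0$. On this end $G(e_0,\cdot)$ is integrable.
\item For all future causal vectors $X,Y$ we have $G(X,Y)\geq0$ (\emph{dominant energy condition}) and $\Ric(X,X)\geq0$ (\emph{strong energy condition}).
\item For every $\kappa\in(0,1)$ there is $R_\kappa$ such that the coordinates of the end extend to a chart of $J^+(\Sigma)$ onto the \emph{boost region} $\{|x|>R_\kappa,\ 0\leq t<\kappa|x|\}$, in which $g-g_0\to0$ uniformly as $|x|\to\infty$.
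\end{enumerate}
\end{defn}

Condition (2) holds in vacuum, for electromagnetic and massless scalar fields, for collisionless matter, and for perfect fluids with $0\leq p\leq\rho$. For maximal vacuum developments with $n=3$, condition (3) is the boost theorem of Christodoulou and O'Murchadha~\cite{COM}, provided the decay in (1) holds for sufficiently many derivatives. Orientable $3$-manifolds are spin. Our results therefore apply to the maximal development of all such complete, orientable vacuum data, whatever their size, topology or second fundamental form.

Fix a sufficiently large $R$ and put
\[
E=\{r\geq R\}\subset\Sigma,\qquad N=I^+(E),\qquad \tau(x)=\sup_{y\in E}\ell(y,x),
\]
where $\ell$ is the time separation, set to zero for unrelated points. Thus $\tau$ is the cosmological time of $N$. The region $N$ includes those parts of black holes that can be entered from outside. In Minkowski space, with time separation $\ell_0$ and Lebesgue measure $|\cdot|$, we write
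\[
\half=\{t>0\},\qquad \ext=\{0<t<|x|\},\qquad D_\Lambda=(0,\Lambda)\times B_\Lambda .
\]

\begin{thm}\label{mainthm}
Let $(M,g)$ be an isolated system. There is a chart $\Phi=(U,y)\colon N_0\to\half$ on an open set $N_0\subseteq N$ of full measure, with $U=\tau+O(1+|\Phi|^{1/2})$, and there is
\[
\Omega\in\{\half,\ext\}
\]
with the following property. For suitable measurable sets $G_\Lambda\subseteq\Phi^{-1}(D_\Lambda)$, as $\Lambda\to\infty$:
\begin{enumerate}
\item $\vol\big(\Phi^{-1}(D_\Lambda)\setminus G_\Lambda\big)+\big|\Phi(G_\Lambda)\,\triangle\,(\Omega\cap D_\Lambda)\big|=o(\Lambda^{n+1})$;
\item $\Phi_*g-g_0\to0$ uniformly on $\Phi(G_\Lambda)$;
\item uniformly for $p,q\in G_\Lambda$,
\[
\ell(p,q)=\ell_0(\Phi(p),\Phi(q))+o(\Lambda),
\]
and $q\in J^+(p)$ implies $|y(q)-y(p)|\leq U(q)-U(p)+o(\Lambda)$.
\end{enumerate}
\end{thm}

We call $\Omega$ the blow-down of $(M,g)$. In (3) the time separation and the causal relation are those of $M$, so curves through the discarded set are allowed, and they create no shortcuts. The convergence is of measured Lorentzian Gromov--Hausdorff type (compare~\cite{BrSa}). Discarding a set is necessary, as the small-mass Schwarzschild limit in \cite[App.~A]{GGM} already indicates (see also Example~\ref{ex:schw}).

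The blow-down $\ext$ is what one expects when a Cauchy horizon issues from a naked singularity. A single observer suffices to exclude it.

\begin{thm}\label{thm:criteria}
For an isolated system the following are equivalent.
\begin{enumerate}
\item The blow-down is $\half$.
\item There are $p,q_j\in N$ with $\tau(q_j)\to\infty$ and $\liminf\ell(p,q_j)/\tau(q_j)>0$.
\item There are $p,q_j\in N$ with $\tau(q_j)\to\infty$ and $\ell(p,q_j)/\tau(q_j)\to1$.
\end{enumerate}
These statements hold if $M$ is future timelike geodesically complete.
\end{thm}

We also obtain convergence of a coarse version of the null distance.

\begin{defn}
Let $G\subseteq N$ and $\eta>0$. The \emph{null distance of $G$ at resolution $\eta$} between distinct points $p,q\in G$ is
\[
\hat d_{G,\eta}(p,q)=\inf\sum_{i=1}^m\max\{|\tau(x_i)-\tau(x_{i-1})|,\eta\}.
\]
The infimum is over chains $p=x_0,\ldots,x_m=q$ in $G$ whose consecutive points are causally related in $M$. We put $\hat d_{G,\eta}(p,p)=0$.
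\end{defn}

For $G=N$ and $\eta=0$ this formula gives the null distance of $\tau$. In Minkowski space the null distance is $\max\{|\Delta t|,|\Delta x|\}$.

\begin{cor}\label{cor:null}
If the blow-down is $\half$, there is $\eta=\eta(\Lambda)=o(\Lambda)$ such that, uniformly for $p,q\in G_\Lambda$,
\[
\hat d_{G_\Lambda,\eta}(p,q)=\max\{|U(p)-U(q)|,\,|y(p)-y(q)|\}+o(\Lambda).
\]
\end{cor}

We do not know whether the resolution can be dispensed with, nor whether $\ext$ occurs for a maximal development of smooth vacuum data with $n=3$. We obtain no rate of convergence.

The main difficulty is to turn the mass into an estimate on a spacetime region. Witten's spinor~\cite{Wit} is almost parallel along a slice of small mass, a fact exploited by Bray and Finster~\cite{BrFi} and by Finster and Kraus~\cite{FiKr}, but it says nothing about the normal direction. We use that the graph of a sufficiently steep time function~\cite{MuSa} is spacelike in $M\times\real$. Its induced metric is a Wick rotation of $g$, like the one used in~\cite{BGH} to estimate the null distance. The two energy conditions together give the dominant energy condition on the product. Witten's argument on the graph then produces a spinor that is almost parallel in \emph{all} spacetime directions. A second extra dimension lets us compare two different Wick rotations.

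The other tools are adapted from known ones: Witten's argument with compact extra dimensions~\cite{Dai}, barriers for Jang's equation~\cite{ScYa}, De Giorgi's iteration, and the passage from integral estimates to distances along most geodesics, as in Cheeger and Colding~\cite{ChCo}.

In Section~\ref{sec:fall} we construct the chart and show that past cones cannot collapse. Section~\ref{sec:spin} contains the spinor estimates. In Section~\ref{sec:cones} we show that most past cones are almost Minkowskian. The three results above are proved in Section~\ref{sec:blow}, which ends with counterexamples.

\section{Falling observers}\label{sec:fall}

In this section we construct the chart $\Phi$ and collect the volume estimates that follow from the strong energy condition.

\subsection{A Painlev\'e--Gullstrand time}

The normal geodesics of $\Sigma$ may diverge, and we know nothing about $\Sigma\setminus E$. We therefore use observers who start on $E$ with an inward velocity. Let
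\[
w(y)=2\sqrt{R(r-R)},\qquad \Gamma=\sqrt{1+|\nabla w|^2},\qquad d\mu=\Gamma\,d\!\vol_h .
\]
The graph of $w$ is Flamm's paraboloid. For $x\in N\cup E$ define
\begin{equation}\label{eq:U}
U(x)=\max\{w(y)+\ell(y,x)\mid y\in E\cap J^-(x)\},
\end{equation}
and set $U=0$ on the rest of $J^+(\Sigma)$. Then $U(x')\geq U(x)+\ell(x,x')$ whenever $x\in N\cup E$ and $x'\in J^+(x)$.

For $|y|>R$ let $\gamma_y$ be the geodesic with $\gamma_y(0)=y$ and $\dot\gamma_y(0)=\Gamma e_0-\nabla w$. Let $c(y)$ be the supremum of all $s$ with $U(\gamma_y(s))=w(y)+s$. We call $\gamma_y|_{[0,c(y))}$ the \emph{line} with \emph{foot} $y$.

\begin{lem}\label{lem:U}
If $R$ is large, the following hold.
\begin{enumerate}
\item Every $x\in N$ equals $\gamma_y(s)$ for some $y$ and $0<s\leq c(y)$. The function $U$ is continuous on $J^+(\Sigma)$ and locally Lipschitz on $N\cup\{r>R\}$.
\item The set $N_0=\{\gamma_y(s)\mid 0<s<c(y)\}$ is open and has full measure in $N$. The map $\Phi(\gamma_y(s))=(w(y)+s,y)$ is a chart on $N_0$, in which
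\[
g=-dU^2+h_U,\qquad d\!\vol=J(s,y)\,ds\,d\mu(y).
\]
At $s=0$ we have $h_U=h+dw^2$ and $J=1$.
\item $J$ is nonincreasing in $s$, and $c(y)\leq nR^{-1/2}r^{3/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $x\in N$ and let $y$ be a maximizer in \eqref{eq:U}. We claim that $|y|>R$ and $\ell(y,x)>0$.

If $|y|=R$ and $\ell(y,x)=0$, the value in \eqref{eq:U} is $0<U(x)$. If $|y|=R$ and $\ell(y,x)>0$, then $\ell(\cdot,x)$ is Lipschitz near $y$, while $w$ has infinite outward slope. If $|y|>R$ and $\ell(y,x)=0$, then $w$ is smooth at $y$, while moving $y$ by $\varepsilon$ in the spatial direction of the null geodesic to $x$ increases $\ell$ by a multiple of $\sqrt\varepsilon$. This proves the claim, and the first variation formula identifies the maximizing geodesic with $\gamma_y$.

The last observation also shows that the causal past of a point of $\partial N\setminus E$ meets $E$ only in $\{r=R\}$. Hence $U$ is continuous. It is locally Lipschitz on $N$ because maximizers locally range over a compact set, and $\ell$ is locally Lipschitz on timelike related pairs~\cite{McC}. Near $\{r>R\}$ it is the smooth solution of the eikonal equation with initial value $w$. Statement (2) now follows as for the distance from a hypersurface~\cite{TrGr}. The omitted points $\gamma_y(c(y))$ form a null set by Fubini's theorem.

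Let $V=-\nabla U=\dot\gamma_y$ and $\theta=\Div V=\partial_s\log J$. On $\Sigma$ the Hessian of $U$ restricts to $\nabla^2w-\Gamma k$, and it vanishes on $V$. Therefore
\[
\theta(0,y)=\Gamma\,\big(-H+\tr_{h+dw^2}k\big),
\]
where $H=\Div_h(\nabla w/\Gamma)$ is the mean curvature of the graph of $w$ in $(E\times\real,h+dz^2)$. Put $b=\sqrt{R/r}$. The Euclidean principal curvatures of the graph are $b/r$, with multiplicity $n-1$, and $-b/(2r)$. Hence
\[
H=\big(n-\tfrac32+O(r^{-\varrho})\big)\,b/r+O(r^{-1-\varrho}).
\]
Since $\varrho>\frac12$ and $n\geq3$, for large $R$ we obtain
\begin{equation}\label{eq:theta}
\theta(0,y)\leq-\Gamma\sqrt R\,r^{-3/2}.
\end{equation}
The Raychaudhuri inequality
\begin{equation}\label{eq:ray}
\partial_s\theta\leq-|\nabla V|^2\leq-\theta^2/n
\end{equation}
now gives (3).
\end{proof}

\begin{lem}\label{lem:speed}
There is $D_0$ such that for all $x\in N$ and $y,y'\in E\cap J^-(x)$,
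\[
|y'|\leq\max\{D_0,\,16\tau(x),\,2|y|\}.
\]
In particular, $0\leq U-\tau\leq C(1+|\Phi|^{1/2})$ on $N_0$.
\end{lem}

\begin{proof}
Let $D=|y'|$ be large. The cylinder $[0,D/8]\times\bar B_{D/2}(y')$ lies in the boost region with $\kappa=\frac12$. In it, causal curves have coordinate speed at most $2$, and $\tau\geq t/2$. If a causal curve from $y'$ to $x$ reaches $t=D/8$, then $\tau(x)\geq D/16$. Otherwise $x$ lies over $\bar B_{D/4}(y')$, the past of $x$ in $J^+(\Sigma)$ stays in the cylinder, and $|y|\geq D/2$.
\end{proof}

\subsection{Rescaling and volume comparison}\label{ssec:rescale}

Fix a sequence $\Lambda_j\to\infty$. From now on we replace $g$ by $\Lambda_j^{-2}g$ and divide $w$, $U$ and all coordinates by $\Lambda_j$. We keep the same letters and usually suppress the index $j$.

Now $E=\{r\geq R_j\}$ with $R_j=R/\Lambda_j\to0$. The metric $h$ is uniformly comparable to $\delta$ on $E$, and $w\to0$ uniformly on bounded sets. Away from the origin, $h\to\delta$ and $\nabla w\to0$ uniformly. Moreover $\mu(E\cap B_\varepsilon)\leq C\varepsilon^n+o(1)$. Integrals over $E$ are taken with respect to $\vol_h$ unless $d\mu$ is written.

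For $T\geq1$ let
\[
P^T=\{x\in N\cup E\mid U(x)<T,\ E\cap J^-(x)\subset B_T\}.
\]
By Lemma~\ref{lem:speed}, the preimage under $\Phi$ of any bounded set lies in some $P^T$ for all large $j$. By Lemma~\ref{lem:U}, $\vol(P^T)\leq T\mu(E\cap B_T)$ is bounded.

The closure of $P^T$ need not be compact. Every compact subset of $J^+(\Sigma)$ is, however, contained in a set
\begin{equation}\label{eq:O}
O=\{x\in M\mid \max_i\ell(x,o_i)>\varepsilon\}
\end{equation}
with finitely many $o_i\in M$ and $\varepsilon>0$. The set $\overline O\cap J^+(\Sigma)$ is compact. For each $j$ we choose $O$ so that $P:=P^T\cap O$ satisfies $\vol(P^T\setminus P)\to0$. If $q\in P$, then $J^-(q)\cap(N\cup E)\subseteq P$.

Constants $C,c>0$ may depend on the isolated system and on $T$, but not on $j$ or $O$. A sequence of sets is \emph{negligible} if its measure tends to zero, and a property holds for \emph{most} points if it fails on a negligible set. We write $F\preceq F'$ if $\{F>F'+\eta\}$ is negligible for every $\eta>0$, and $F\approx F'$ if also $F'\preceq F$.

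Let $q\in P\cap N$, and let $f=\ell(\cdot,q)$ or $f=\ell(q,\cdot)$. Outside a relatively closed null subset of $\{f>0\}$, each point $x$ is joined to $q$ by a unique maximizing geodesic, and $f$ is smooth. We denote the future unit tangent of this geodesic by $W$. We write $x_\lambda$ for its point with $f(x_\lambda)=\lambda f(x)$. The Lorentz factor between the two families of geodesics is
\[
u=-g(V,W)=|Vf|\geq1 .
\]
Along a line, $f$ is monotone with values in $[0,T]$. Since $J\leq1$,
\begin{equation}\label{eq:thin}
\vol(P\cap\{0<f<a\})+\vol(P\cap\{U<a\})\leq Ca,\qquad \int_{P\cap\{f>0\}}u\leq C .
\end{equation}

We use the Lorentzian Bishop--Gromov inequality~\cite{TrGr} in the following form. In polar coordinates around $q$, along maximizing geodesics, the volume density divided by $f^n$ is nonincreasing in $f$ and at most $1$. Hence $\exp_q^{-1}$ does not decrease volume, and
\begin{equation}\label{eq:mcp}
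x\mapsto x_\lambda\quad\text{is injective with Jacobian at least }\lambda^{n+1}.
\end{equation}

Suppose that $f=\ell(\cdot,q)$. By the theorems of Rademacher and Sard, almost every $y\in E\cap I^-(q)$ is joined to $q$ by a unique maximizer, along which it is not conjugate to $q$. The flux density of these geodesics through $\Sigma$ is
\[
\hat u=-g(e_0,W)=\sqrt{1+|\nabla^\Sigma f|^2}.
\]
Thus, for measurable $F\geq0$,
\begin{equation}\label{eq:base}
\int_{I^-(q)\cap N}F\;\geq\;\int_{E\cap I^-(q)}f\hat u\int_0^1F(y_\lambda)\,\lambda^n\,d\lambda .
\end{equation}
The facts about $f$ in this subsection hold equally for $q\in P^T\cap N$, with $P^T$ in place of $P$.

\subsection{Past cones do not collapse}

The next lemma says that the time separation from an arbitrary point cannot have a thin spike on $E$. The parameter $A$ is needed only for Theorem~\ref{thm:criteria}.

\begin{lem}\label{lem:degiorgi}
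Fix $A\geq0$ and $a_0>0$. There is $c>0$ such that the following holds for large $j$. Let $q\in P^T\cap N$, and let $m$ be the maximum of
\[
\varphi=\ell(\cdot,q)+w-Ar^2
\]
on $E\cap J^-(q)$. Then $|\{\varphi>a\}|\geq c\,(m-a)^n$ whenever $a_0\leq a<m$.
\end{lem}

\begin{proof}
Let $f=\ell(\cdot,q)$ and $\tilde w=w-Ar^2$, and define $\tilde U$ by \eqref{eq:U} with $\tilde w$ in place of $w$. We may assume that $w\leq a_0/4$ on $B_T$. As in Lemma~\ref{lem:U}, every $x\in J^-(q)$ with $\tilde U(x)>a_0/2$ is the endpoint of a maximizing geodesic with initial velocity $\tilde\Gamma e_0-\nabla\tilde w$. This geodesic has length at least $a_0/4$.

Over $B_T$, the Euclidean principal curvatures of the graphs of $w$ and $\tilde w$ differ by at most a constant $C_A$. So \eqref{eq:theta} becomes
\[
\tilde\theta(0,y)\leq\tilde\Gamma\,\big(C_A-\sqrt{R_j}\,r^{-3/2}\big).
\]
By \eqref{eq:ray}, the geodesics with $|y|\leq2R_j$ stop maximizing before time $CR_j$. For the others, $\tilde\Gamma$ and the Jacobian are bounded up to time $T$.

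Let $S_a=\{y\in E\cap J^-(q)\mid |y|>2R_j,\ \varphi(y)>a\}$. Taking $x=q$ above shows that $S_a$ is nonempty and open for $a_0\leq a<m$.

Let $y\in S_a$, so that $f(y)>a_0/2$. Let $x$ be a point with $f(x)\leq a_0/2$ on a maximizer from $y$ to $q$. Then $\tilde U(x)\geq\varphi(y)-f(x)>a_0/2$. The point $y'$ realizing $\tilde U(x)$ therefore has $|y'|>2R_j$, and
\[
\varphi(y')\geq f(x)+\tilde U(x)>a.
\]
So $y'\in S_a$, and all such points $x$ together have volume at most $C|S_a|$. By \eqref{eq:base} their volume is at least $c\int_{S_a}\hat u$. Since $|\nabla\varphi|\leq C\hat u$ on $S_a$, we obtain
\[
\int_{S_a}|\nabla\varphi|\leq C|S_a| .
\]

The $L^1$ Sobolev inequality holds, with a scale-invariant constant, for functions of bounded support on the exterior of a ball. Applied to $(\varphi-a)_+$, it gives
\[
(a'-a)\,|S_{a'}|^{(n-1)/n}\leq C|S_a|\qquad\text{for }a'>a .
\]
By Stampacchia's form of De Giorgi's iteration~\cite[Ch.~II, Lem.~B.1]{KiSt}, $|S_{a'}|=0$ for $a'=a+C|S_a|^{1/n}$. Hence $m-a\leq C|S_a|^{1/n}$.
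\end{proof}

\section{Spinors}\label{sec:spin}

In this section we show that the Lorentz factor $u$ is almost constant along most maximizing geodesics.

\subsection{Witten's inequality with two extra dimensions}

Let $\tor$ be a flat rectangular $2$-torus with coordinates $z=(z_1,z_2)$.

\begin{lem}\label{lem:dec}
The product $(M\times\tor,\,g+dz_1^2+dz_2^2)$ satisfies the dominant energy condition.
\end{lem}

\begin{proof}
Let $S$ be the scalar curvature of $g$. The Einstein tensor of the product is $G-\frac12S\,(dz_1^2+dz_2^2)$. It therefore suffices to show that $G(X,Y)\geq\frac12|S|$ for future unit vectors $X,Y\in TM$.

Write $X=Z+Z'$ and $Y=Z-Z'$. Then $Z$ is timelike, $Z'\perp Z$, and $|Z|^2-|Z'|^2=1$. Let $\rho=G(Z,Z)/|Z|^2$. By the dominant energy condition, $G(e,e)\leq\rho$ for unit vectors $e\perp Z$. Hence $G(X,Y)=G(Z,Z)-G(Z',Z')\geq\rho$. Also $-\frac{n-1}2S=\tr G\leq(n-1)\rho$, so $\rho\geq-\frac12S$. The strong energy condition says that $\rho\geq\frac12S$.
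\end{proof}

We give $\tor$ the trivial spin structure. The spinor bundle of $M\times\tor$ and its connection are then pulled back from $M$. The bundle has a parallel indefinite Hermitian form $\langle\cdot,\cdot\rangle$. For a future unit vector $X$, Clifford multiplication by $X$ is an involution, and $|\psi|_X^2=\langle\psi,X\cdot\psi\rangle$ is positive definite. We measure tensors in the norm defined by $X$ as well.

If $\psi=\psi_++\psi_-$ is the decomposition into eigenspinors of $X$, then $\langle\psi,\psi\rangle=|\psi_+|_X^2-|\psi_-|_X^2$. The \emph{current} $Z\in TM$ of $\psi$, defined by $g(Z,Y)=-\langle\psi,Y\cdot\psi\rangle$, is future causal and satisfies
\begin{equation}\label{eq:current}
Z=|\psi|_X^2\,X+O(|\psi_+|_X|\psi_-|_X).
\end{equation}
Since $|\langle\psi,\psi\rangle|\leq-g(Z,X)$ for every future unit $X\in TM$, the Lorentzian length of $Z$ is at least $|\langle\psi,\psi\rangle|$. The triangle inequality for rapidities then gives, for future unit $X,Y\in TM$,
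\begin{equation}\label{eq:rapidity}
-g(X,Y)\,\langle\psi,\psi\rangle^2\leq2\,|\psi|_X^2\,|\psi|_Y^2 .
\end{equation}

Let $\psi_0$ be a unit spinor on $E$ that is constant in an asymptotic orthonormal frame and satisfies $e_0\cdot\psi_0=\psi_0$. Put $\varepsilon_j=\Lambda_j^{2-n}$. Then $\int_E|\nabla\psi_0|^2\leq C\varepsilon_j$, and the rescaled ADM energy and momentum are $O(\varepsilon_j)$. Graphs over $\Sigma\times\tor$ refer to a smooth splitting $M=\real\times\Sigma$ with timelike $\real$-lines and $\Sigma=\{0\}\times\Sigma$, which exists by~\cite{BeSa}.

\begin{lem}\label{lem:witten}
Let $\slice\subset M\times\tor$ be a Lipschitz graph over $\Sigma\times\tor$ that is uniformly spacelike and equals $\Sigma\times\tor$ outside a compact set. Suppose that $\slice\supset E'\times I$, where $E'=\{r>R'\}\subset E$ and $I\subseteq\tor$ is open and nonempty. Then there is a spinor field $\Psi\in H^1_{\mathrm{loc}}(\slice)$ with
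\[
\int_\slice|\nabla\Psi|^2+\int_{E'\times I}r^{-2}|\Psi-\psi_0|^2\leq C\,|\tor|\,\varepsilon_j .
\]
Here $\nabla$ is the spacetime connection along $\slice$, norms are taken with respect to the unit normal, and $C$ is independent of $\slice$.
\end{lem}

\begin{proof}
Suppose first that $\slice$ is smooth. We recall the standard argument \cite{Wit,PaTa,BaCh,Dai}. Let $\mathcal D=\sum_ie_i\cdot\nabla_{e_i}$ be the hypersurface Dirac operator. Let $\psi_1$ be a cut-off of $\psi_0$, supported in the part of the end where $\slice=\Sigma\times\tor$. By Witten's identity and Lemma~\ref{lem:dec}, every compactly supported $\chi$ satisfies
\[
\|\nabla\chi\|_2\leq\|\mathcal D\chi\|_2,\qquad \|\nabla(\psi_1+\chi)\|_2^2\leq\|\mathcal D(\psi_1+\chi)\|_2^2+\mathcal B .
\]
The boundary term $\mathcal B$ is $|\tor|$ times a linear combination of the ADM energy and momentum. It does not depend on $\slice$.

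For large $R$, Hardy's inequality $\int r^{-2}|\chi|^2\leq C\int|\nabla\chi|^2$ holds for fields of bounded support on each $\{r>R'\}\subset E$. So the completion $\mathcal H$ of the compactly supported fields in the norm $\|\nabla\chi\|_2$ lies in $H^1_{\mathrm{loc}}$, and $\mathcal D\colon\mathcal H\to L^2$ has closed range.

A field $\eta\in L^2$ orthogonal to the range solves $\mathcal D\eta=0$. Since $\slice$ is complete, cutting off $\eta$ in the first inequality gives $\nabla\eta=0$. The connection coefficients are integrable along the rays of the end, so $\eta\in L^2$ forces $\eta=0$. We can thus solve $\mathcal D\Psi=0$ with $\Psi\in\psi_1+\mathcal H$. Then $\|\nabla\Psi\|_2^2\leq\mathcal B$, and Hardy's inequality for $\Psi-\psi_0$ bounds the second integral.

In general we mollify the graph function. The spacelike slopes at a point form a convex set, so the smooth graphs are uniformly spacelike. Their slopes converge boundedly almost everywhere, and they eventually contain any slightly smaller product $E''\times I'$. The corresponding spinors are bounded in $H^1_{\mathrm{loc}}$, and a weak limit satisfies the estimate.
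\end{proof}

\subsection{Two Wick rotations on one slice}

Let $E'=\{y\in E\mid w(y)>1/\Lambda_j\}$ and $P'=P\cap\{U>1/\Lambda_j\}$. Before rescaling, $E'$ is a fixed exterior region on which $\nabla w$ is bounded. The set $P\setminus P'$ is negligible.

\begin{prop}\label{prop:spinors}
Let $q\in P\cap N$, let $f=\ell(\cdot,q)$ or $f=\ell(q,\cdot)$, and let $a\in(0,1)$. Put $P_a=P'\cap\{f>a\}$. There are $H^1_{\mathrm{loc}}$ spinor fields $\psi$ on $P'$ and $\chi$ on $P_a$ such that
\begin{align}
\int_{P'}|\nabla\psi|_V^2+\int_{P_a}|\nabla\chi|_W^2&\leq C\varepsilon_j,\label{eq:S1}\\
\int_{P_a\cap\{u\leq B\}}|\psi-\chi|_V^2&\leq C_B\,\varepsilon_j\qquad\text{for every }B,\label{eq:S2}\\
\int_{E'\cap P'}|\psi-\psi_0|_{e_0}^2+\int_{E'\cap P_a}|\chi-\psi_0|_{e_0}^2&\leq C\varepsilon_j .\label{eq:S3}
\end{align}
The constants do not depend on $q$.
\end{prop}

\begin{proof}
Call a locally Lipschitz function \emph{steep} if its gradient is almost everywhere past-directed timelike of length at least $1$. Maxima, minima and convex combinations of steep functions are steep.

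\medskip
\textbf{Step 1. Two steep functions.} On $\{U>0\}$ let $F_0=U$. If $f=\ell(\cdot,q)$, let
\[
F_1=\min\{T-f+\tfrac{4T}a(a-f)_+,\ U+T\}\quad\text{where }f>0,
\]
and $F_1=U+T$ elsewhere. If $f=\ell(q,\cdot)$, let
\[
F_1=\max\{T+f-\tfrac{4T}a(a-f)_+,\ U\}.
\]
In both cases the term involving $f$ is inactive where $f\leq a/2$, so $F_1$ is steep. Moreover $F_1\geq0$ and $|F_1-F_0|\leq T$. On $P$ both functions are at most $2T$, and on $P_a$ we have $\nabla F_1=-W$.

\medskip
\textbf{Step 2. The slice.} Let $\beta(z_1)$ be a periodic tent function with slopes $\pm\frac12$ and range $[-1,2T+1]$, with $\beta=z_1/2$ on one increasing branch. Let $\alpha(z_2)\in[0,1]$ be periodic with $|\alpha'|\leq1/(2T)$. We require $\alpha=0$ on a unit interval $I_0$ and $\alpha=1$ on a unit interval $I_1$. The periods, which depend only on $T$, define $\tor$. Put
\[
F(x,z_2)=(1-\alpha(z_2))F_0(x)+\alpha(z_2)F_1(x).
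\]
The $M$-component of the gradient of $F-\beta$ has length at least $1$, while the $\tor$-component has squared length at most $\frac12$. So this gradient is timelike.

Let $\slice$ be the boundary of the past set
\[
\big(J^-(\Sigma)\times\tor\big)\cup\big\{(x,z)\mid x\in O,\ \text{and }U(x)<1/\Lambda_j\text{ or }F(x,z_2)<\beta(z_1)\big\}.
\]
The sets entering this formula are locally bounded by level sets of Lipschitz functions with uniformly timelike gradient, and $\overline O\cap J^+(\Sigma)$ is compact. Hence $\slice$ is a uniformly spacelike Lipschitz graph that equals $\Sigma\times\tor$ outside a compact set. It contains
\begin{enumerate}
\item the points $(x,2F(x,z_2),z_2)$ with $x\in P'$, and
\item the points $(y,z)$ with $y\in E'$ and $\beta(z_1)\leq F(y,z_2)$, and in particular $E'\times\{\beta<0\}$.
\end{enumerate}
Let $\Psi$ be the field from Lemma~\ref{lem:witten}, and define
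\[
\psi(x)=\int_{I_0}\Psi(x,2F_0(x),z_2)\,dz_2,\qquad \chi(x)=\int_{I_1}\Psi(x,2F_1(x),z_2)\,dz_2 .
\]

\medskip
\textbf{Step 3. The estimates.} For $z_2\in I_0$, the part (1) of $\slice$ has unit normal $(2V+\partial_{z_1})/\sqrt3$. Its metric is
\[
g+4\,dU^2+dz_2^2=3\,dU^2+h_U+dz_2^2 .
\]
So its norms and its volume are uniformly comparable to those defined by $V$. For $z_2\in I_1$ and $x\in P_a$ the same holds with $W$. This proves \eqref{eq:S1}.

Let $x\in P_a$ with $u(x)\leq B$. Along the curve $z_2\mapsto(x,2F(x,z_2),z_2)$, the normal of $\slice$ has Lorentz factor at most $C_B$ relative to $V$. The curve has bounded speed, and the volume element of $\slice$ is at least $c\,d\!\vol\,dz_2$. Integrating $\nabla\Psi$ along these curves gives \eqref{eq:S2}.

Finally, by (2), the point $(y,2F_i(y),z_2)$ with $z_2\in I_i$ is joined to $E'\times\{\beta<0\}$ by a $z_1$-segment inside $\slice\cap(\Sigma\times\tor)$. Integrating along these segments, and using the second term in Lemma~\ref{lem:witten} on $B_T$, gives \eqref{eq:S3}.
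\end{proof}

\subsection{Conservation of the Lorentz factor}

In Minkowski space $fu=|t-t(q)|$. We now prove one of the two inequalities.

\begin{prop}\label{prop:boost}
Let $q=q_j\in P\cap N$ be any sequence.
\begin{enumerate}
\item For $f=\ell(\cdot,q)$ and for $f=\ell(q,\cdot)$ we have $fu\preceq|U-U(q)|$ on $P\cap\{f>0\}$.
\item Let $f=\ell(\cdot,q)$, $a>0$ and $E_a=\{y\in E\mid |y|>a,\ f(y)>a\}$. Then $\hat u(y)\approx u(y_\lambda)$ on $E_a\times(0,1)$, and
\[
\int_{E_a}\big(f\hat u-U(q)\big)_+\to0 .
\]
\end{enumerate}
\end{prop}

\begin{proof}
Fix $a,\lambda_0\in(0,1)$ and apply Proposition~\ref{prop:spinors} with $a\lambda_0$ in place of $a$. Sobolev fields are absolutely continuous along almost all of the geodesics below, because these form smooth foliations away from the cut loci.

\medskip
\textbf{Step 1. The spinors are aligned with $V$.} Decompose $\psi$ with respect to $V$, and let $e=\big||\psi_+|_V-1\big|+|\psi_-|_V$. At a foot $y\in E'$ we have $e\leq C(|\psi-\psi_0|_{e_0}+|\nabla w|)$. Since $V$ is parallel along lines, $|\partial_se|\leq2|\nabla\psi|_V$. As $J$ is nonincreasing,
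\[
J(s,y)\,e(\gamma_y(s))^2\leq2e(y)^2+8T\int_0^s|\nabla\psi|_V^2\,J\,ds' .
\]
By \eqref{eq:S1} and \eqref{eq:S3},
\begin{equation}\label{eq:aligned}
\int_{E'\cap P}\sup_s\,(Je^2)\,d\mu\to0,
\end{equation}
where the supremum is over the part of the line in $P$. Thus $e\approx0$ on $P$.

By \eqref{eq:current} and \eqref{eq:S2}, on the set $P_{a\lambda_0}\cap\{u\leq B\}$,
\begin{equation}\label{eq:chi}
\langle\chi,\chi\rangle\approx1,\qquad|\chi|_W^2\approx u .
\end{equation}
Since $\vol\{u>B\}\leq C/B$ by \eqref{eq:thin}, this holds on all of $P_{a\lambda_0}$.

\medskip
\textbf{Step 2. Proof of (1).} Let $x\in P_a$ and $\lambda\in[\lambda_0,1]$, so that $x_\lambda\in P_{a\lambda_0}$. The field $W$ is parallel along the geodesic. So the oscillation of $|\chi|_W$ on this segment is at most $T\int_{\lambda_0}^1|\nabla\chi|_W(x_\lambda)\,d\lambda$. This tends to zero in $L^2(P_a)$, by \eqref{eq:mcp} and \eqref{eq:S1}.

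By \eqref{eq:mcp} again, \eqref{eq:chi} holds at $x_\lambda$ for most $(x,\lambda)$. Hence $u(x_\lambda)\approx u(x)$, and
\[
|U(x)-U(q)|=f(x)\int_0^1u(x_\lambda)\,d\lambda\;\succeq\;(1-\lambda_0)f(x)u(x).
\]
Letting $a,\lambda_0\to0$ and using \eqref{eq:thin} proves (1).

\medskip
\textbf{Step 3. Proof of (2).} Give $E_a$ the measure $\sigma=\hat u\vol_h$. By \eqref{eq:base}, its total mass is bounded, and $(y,\lambda)\mapsto y_\lambda$ maps $\sigma\otimes d\lambda$ on $E_a\times[\lambda_0,1]$ to a measure of bounded density. The argument of Step 2 therefore applies to these geodesics. With respect to $\sigma\otimes d\lambda$ it gives
\[
|\chi(y)|_W^2\approx u(y_\lambda),\qquad\langle\chi(y),\chi(y)\rangle\approx1 .
\]
For the second relation we use that $|W\langle\chi,\chi\rangle|\leq2|\chi|_W|\nabla\chi|_W$. By \eqref{eq:thin}, $|\chi(y)|_W$ is bounded in $\sigma$-measure.

We must exclude that $\sigma$ concentrates where $\hat u$ is large. Let $\eta>0$. For large $j$, outside a set of $\sigma$-measure $\eta$, \eqref{eq:rapidity} gives $\hat u\leq C_\eta|\chi|_{e_0}^2$. The set $\{\hat u>B\}$ has volume at most $C/B$ in $E_a$. Hence, by \eqref{eq:S3},
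\begin{equation}\label{eq:equi}
\limsup_j\sigma\{\hat u>B\}\leq\eta+C_\eta\,C/B .
\end{equation}
On $\{\hat u\leq B\}$, \eqref{eq:S3} and \eqref{eq:current} give $|\chi|_W^2\approx\hat u$. So $\hat u(y)\approx u(y_\lambda)$ with respect to $\sigma\otimes d\lambda$. As in Step 2, it follows that $f\hat u\preceq U(q)$. By \eqref{eq:equi} the convergence holds in $L^1$.
\end{proof}

\section{Light cones}\label{sec:cones}

In this section we prove that $\Phi$ is an almost isometry on most of $P$. For $\xi=(t,y_*)\in\half$ let $\mathcal C(\xi)$ be the past of $\xi$ in $\half$. It has volume $c_nt^{n+1}$, where $c_n=|B_1|/(n+1)$. Its \emph{profile} is the function
\[
f_\xi(y)=\ell_0((0,y),\xi)=\sqrt{(t^2-|y-y_*|^2)_+}\,.
\]

\subsection{Typical cones}

\begin{lem}\label{lem:typical}
There are sets $P^*\subseteq P\cap N_0$, with $P\setminus P^*$ negligible, such that uniformly for $q\in P^*$, and for each fixed $s>0$,
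\begin{align*}
\vol(I^-(q)\cap N)&\leq c_nU(q)^{n+1}+o(1),\\
\vol\big(I^+(q)\cap P\cap\{U<U(q)+s\}\big)&\leq c_ns^{n+1}+o(1).
\end{align*}
\end{lem}

\begin{proof}
For $p\in I^-(q)$ let $u^-$ and $u^+$ be the Lorentz factors of the maximizer from $p$ to $q$, relative to $V(p)$ and $V(q)$. Proposition~\ref{prop:boost}(1) holds for all sequences of vertices. By Fubini's theorem,
\[
\ell(p,q)\,u^\pm\preceq U(q)-U(p)
\]
on the timelike related pairs in $P\times P$. Applying Fubini's theorem again, we find $P^*$ such that these inequalities hold in one variable whenever the other runs through a sequence in $P^*$.

Now $\ell(p,q)u^+$ is the absolute value of the time component of $\exp_q^{-1}(p)$ with respect to $V(q)$. So $\exp_q^{-1}$ maps most of $I^-(q)\cap N$ into a cone of height $U(q)+o(1)$. Since $\exp_q^{-1}$ does not decrease volume, the first bound follows. The second follows in the same way from the inequality for $u^-$.
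\end{proof}

\begin{prop}\label{prop:cone}
Let $q=q_j\in P^*$ with $U(q)\to t>0$, and let $f=\ell(\cdot,q)$. After passing to a subsequence there is $\xi=(t,y_*)$ such that:
\begin{enumerate}
\item $f|_E$, extended by zero, converges to $f_\xi$ in $L^1(\real^n)$;
\item the density of $\Phi_*(\vol|_{I^-(q)\cap N})$ converges in $L^1$ to the indicator function of $\mathcal C(\xi)$;
\item $f\approx\ell_0(\Phi(\cdot),\xi)$ on $P$.
\end{enumerate}
\end{prop}

\begin{proof}
\textbf{Step 1. The profile is at least Minkowskian.} On $E_a$ we have $|\nabla f^2|=2\sqrt{(f\hat u)^2-f^2}$. By Proposition~\ref{prop:boost}(2),
\[
\big|\nabla\max\{f,a\}^2\big|\leq2\sqrt{\big(t^2-\max\{f,a\}^2\big)_+}+o(1)\qquad\text{on }\{r>a\},
\]
where the error tends to zero in $L^1$. By compactness in $BV$ and a diagonal argument, a subsequence of $f|_E$ converges in $L^1(\real^n)$ to a function $f_\infty\leq t$ supported in $\bar B_T$.

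The inequality passes to the limit on $\real^n\setminus\{0\}$. Letting $a\to0$, we see that $f_\infty^2$ is Lipschitz and that $\sqrt{t^2-f_\infty^2}$ is $1$-Lipschitz on $\real^n$. By Lemma~\ref{lem:degiorgi} with $A=0$, the maximum of $f_\infty$ is $t$. If it is attained at $y_*$, then $f_\infty\geq f_\xi$ for $\xi=(t,y_*)$.

\medskip
\textbf{Step 2. Volume forces equality.} Let $Q=f_\infty^2/2$. We have $f\hat u=\sqrt{f^2+|\nabla(f^2/2)|^2}$, and the integral of this convex expression is lower semicontinuous. We apply this to $\max\{f,a\}$ away from the origin and let $a\to0$. Together with \eqref{eq:base} and Lemma~\ref{lem:typical}, this gives
\begin{equation}\label{eq:pinch}
\int_{\real^n}\sqrt{f_\infty^2+|\nabla Q|^2}\leq(n+1)\liminf\vol(I^-(q)\cap N)\leq t\,|B_t| .
\end{equation}

Let $X=(y-y_*)/\max\{t,|y-y_*|\}$. Then $(f_\xi/t)^2+|X|^2=1$, and $\Div X>0$ almost everywhere. The left-hand side of \eqref{eq:pinch} is therefore at least
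\[
\int\big(f_\infty f_\xi/t-X\cdot\nabla Q\big)=\int\big(f_\infty f_\xi/t+\tfrac12f_\infty^2\Div X\big).
\]
The last expression is strictly increasing in $f_\infty$, and it equals $t|B_t|$ for $f_\infty=f_\xi$. Hence $f_\infty=f_\xi$, which is (1), and
\begin{equation}\label{eq:conevol}
\vol(I^-(q)\cap N)\to c_nt^{n+1}.
\end{equation}

Let $B=B_t(y_*)$, and let $B'$ be an open set with compact closure in $B\setminus\{0\}$. For small $a$, the same lower semicontinuity gives $\liminf\int_{B'\cap E_a}f\hat u\geq t|B'|$. Together with Proposition~\ref{prop:boost}(2), this shows that
\begin{equation}\label{eq:fu}
f\hat u\approx t\qquad\text{on }B .
\end{equation}

\medskip
\textbf{Step 3. The reverse of Proposition~\ref{prop:boost}(1).} By \eqref{eq:fu} and Proposition~\ref{prop:boost}(2), $f(y)u(y_\lambda)\approx t$ on $B\times(0,1)$. At $x=y_\lambda$ we thus have $f(x)u(x)\approx\lambda t$ and
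\[
t-U(x)=t-w(y)-f(y)\int_\lambda^1u(y_{\lambda'})\,d\lambda'\preceq\lambda t .
\]
By \eqref{eq:base} and \eqref{eq:fu}, the points $x$ obtained in this way have volume at least $c_nt^{n+1}-o(1)$. By \eqref{eq:conevol} they make up most of $I^-(q)\cap N$. Therefore
\begin{equation}\label{eq:reverse}
fu\succeq t-U\qquad\text{on }I^-(q)\cap N .
\end{equation}

\medskip
\textbf{Step 4. The lines fill the cone.} Fix $\eta>0$, and let $\mathcal N\subset I^-(q)\cap N$ be the negligible set on which $fu<t-U-\eta$. For $x=\gamma_y(s)\in I^-(q)$, let $l(x)$ be the time that the line spends in $\mathcal N$ before reaching $x$. Since $J$ is nonincreasing, $\int l\leq T\vol(\mathcal N)\to0$.

Along lines, $\partial_sf^2=-2fu$. Hence
\[
f(x)^2\leq f(y)^2-(t-w(y))^2+(t-U(x))^2+2T\,(\eta+l(x)).
\]
The points of $I^-(q)\cap N$ with foot outside $B$ have volume at most $\int_{E\setminus B}f\,d\mu$, which tends to zero. Using (1), we conclude that on $I^-(q)\cap N$,
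\begin{equation}\label{eq:upper}
0<f(x)^2\preceq(t-U(x))^2-|y(x)-y_*|^2 .
\end{equation}

So $\Phi$ maps most of $I^-(q)\cap N$ into any given neighborhood of $\mathcal C(\xi)$. The density of $\Phi_*\vol$ is $(1+o(1))J\leq1+o(1)$ away from the axis $\{y=0\}$, and a thin neighborhood of the axis carries little volume. Now \eqref{eq:conevol} implies (2).

By \eqref{eq:base} and \eqref{eq:fu},
\[
\liminf\int_{I^-(q)\cap N}f\;\geq\;\frac t{n+2}\int f_\xi\;=\;\int_{\mathcal C(\xi)}\ell_0(\cdot,\xi).
\]
Together with \eqref{eq:upper} and (2), this gives (3) on $I^-(q)$. Since $\Phi$ is injective, (2) also shows that the points of $P\setminus I^-(q)$ mapped into $\mathcal C(\xi)$ form a negligible set. This proves (3) on all of $P$.
\end{proof}

\subsection{Locating the vertices}

Proposition~\ref{prop:cone} does not say that $\xi$ is close to $\Phi(q)$. We obtain this by counting timelike related pairs in two ways.

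\begin{prop}\label{prop:iso}
There are sets $G\subseteq P^*$, with $P\setminus G$ negligible, such that uniformly for $p,q\in G$:
\begin{enumerate}
\item $\ell(p,q)-\ell_0(\Phi(p),\Phi(q))\to0$, and $q\in J^+(p)$ implies $|y(q)-y(p)|\leq U(q)-U(p)+o(1)$;
\item $\Phi_*g-g_0\to0$ at $\Phi(q)$;
\item statements (1) and (2) of Proposition~\ref{prop:cone} hold with $\xi=\Phi(q)$, in the sense that the $L^1$ differences tend to zero.
\end{enumerate}
\end{prop}

\begin{proof}
For $q\in P^*$ choose measurably a point $\Xi(q)=(U(q),y_q)$ whose profile minimizes the $L^1$ distance from $\ell(\cdot,q)|_E$ up to $1/j$. A profile determines its vertex. Arguing by contradiction, we see that the conclusions of Proposition~\ref{prop:cone} hold with $\xi=\Xi(q)$, uniformly on $P^*\cap\{U\geq a\}$ for each $a>0$.

If $q\in J^+(p)$, then $\ell(\cdot,p)\leq\ell(\cdot,q)$. Comparing profiles gives
\begin{equation}\label{eq:nested}
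|y_q-y_p|\leq U(q)-U(p)+o(1).
\end{equation}
Let $a\to0$ slowly and remove $\{U<a\}$ from $P^*$. All these statements are then uniform on $P^*$.

\medskip
\textbf{Step 1. Most points have a large future.} For $s>0$ let
\[
v_s(p)=\vol\big(I^+(p)\cap P\cap\{U<U(p)+s\}\big).
\]
By Fubini's theorem, Proposition~\ref{prop:cone}(2) and \eqref{eq:thin},
\begin{align*}
\int_Pv_s&=\int_P\vol\big(I^-(q)\cap N\cap\{U>U(q)-s\}\big)\,d\!\vol(q)\\
&\geq c_ns^{n+1}\big(\vol(P)-Cs\big)-o(1).
\end{align*}
By Lemma~\ref{lem:typical}, $v_s\leq c_ns^{n+1}+o(1)$ on $P^*$. Hence
\begin{equation}\label{eq:future}
\vol\{p\in P\mid v_s(p)<\tfrac12c_ns^{n+1}\}\leq Cs+o(1).
\end{equation}

\medskip
\textbf{Step 2. $\Xi\approx\Phi$ and $J\approx1$.} Fix $\eta>0$. By Proposition~\ref{prop:cone}(2), most pairs $(p,q)\in P^*\times P^*$ with $p\in I^-(q)$ satisfy $\Phi(p)\in\mathcal C(\Xi(q))$ and $J(p)>1-\eta$. Therefore most $p$ outside the set in \eqref{eq:future} belong to such a pair with $U(q)-U(p)<s$.

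For these points $J(p)>1-\eta$ and $|y(p)-y_q|<s$. By \eqref{eq:nested}, $|y(p)-y_p|\leq2s+o(1)$. Since $s$ and $\eta$ are arbitrary, $\Xi\approx\Phi$ and $J\approx1$ on $P$.

\medskip
\textbf{Step 3. The metric tensor.} Fix $a,\eta>0$. Outside a subset of $P$ of volume $Ca+o(1)$, a point $\gamma_y(s)$ has $s+a<c(y)$ and $J(s+a,y)\geq e^{-\eta}$. This follows from $J\approx1$, because each line contributes an interval of length at most $a$ to the remaining exceptions. By \eqref{eq:ray} and $\theta\leq0$,
\[
\int_0^s|\nabla V|^2\,ds'\leq-\theta(s,y)\leq\eta/a .
\]
Since $\partial_sh_U=2\nabla V$, the metric $h_U$ differs from $h+dw^2$ by a factor of at most $\exp(2\sqrt{T\eta/a})$. Letting first $\eta$ and then $a$ tend to zero shows that $\Phi_*g\approx g_0$ on $P$.

\medskip
\textbf{Step 4. Uniformity.} Let $s=s_j\to0$ so slowly that \eqref{eq:future} remains valid, that the error in \eqref{eq:nested} is at most $s$, and that the following quantities are $o(s^{n+1})$:
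\begin{itemize}
\item the volumes of $P\setminus P^*$ and of $\{|\Xi-\Phi|>s\}$;
\item uniformly for $q\in P^*$, the $L^1$ error in Proposition~\ref{prop:cone}(2) and the volume of $\{|\ell(\cdot,q)-\ell_0(\Phi(\cdot),\Xi(q))|>s\}$.
\end{itemize}
Let $G$ be the set of $p\in P^*$ at which $U\geq s$, $v_s\geq\frac12c_ns^{n+1}$, $|\Xi-\Phi|\leq s$ and $|\Phi_*g-g_0|\leq s$. If $s$ tends to zero slowly enough, $P\setminus G$ is negligible. Statements (2) and (3) and the second part of (1) are then clear.

Let $p,q\in G$. Both $I^-(p)\cap P$ and $I^+(p)\cap P$ contain volume at least $\frac12c_ns^{n+1}$ within $\{|U-U(p)|<s\}$. We can therefore choose $x^\pm\in I^\pm(p)\cap P^*$ in this slab such that
\[
|\Xi(x^\pm)-\Phi(x^\pm)|\leq s,\qquad|\ell(x^\pm,q)-\ell_0(\Phi(x^\pm),\Xi(q))|\leq s .
\]
By \eqref{eq:nested}, $|\Phi(x^\pm)-\Phi(p)|\leq Cs$. Since $\ell(x^+,q)\leq\ell(p,q)\leq\ell(x^-,q)$ and $\ell_0$ is uniformly continuous on bounded sets, (1) follows.
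\end{proof}

\section{The blow-down}\label{sec:blow}

In this section we prove the results stated in the introduction.

\subsection{Proof of Theorem~\ref{mainthm}}

The chart and the estimate for $U-\tau$ are provided by Lemmas~\ref{lem:U} and~\ref{lem:speed}.

\medskip
\textbf{Step 1. Subsequential limits.} Let $\Lambda_j\to\infty$. Apply Proposition~\ref{prop:iso} with $T=T_j\to\infty$, growing so slowly that all errors still tend to zero, and call the resulting sets $G_j$. The functions
\[
\Theta_j(x)=\sup_{q\in G_j}\big(U(q)-|x-y(q)|\big)
\]
are $1$-Lipschitz.

Let $0<t<|x|$. Consider a small coordinate ball around $(t,x)$ in a rescaled boost region. On the part of its past that lies in $J^+(\Sigma)$, the metrics converge uniformly to $g_0$. So for $q$ in this ball, $\ell(\cdot,q)|_E$ converges to the profile determined by the coordinates of $q$. The ball has volume bounded below, and hence meets $G_j$. By Proposition~\ref{prop:iso}(3), $\Phi(G_j)$ comes arbitrarily close to $(t,x)$. Thus $\liminf\Theta_j(x)\geq|x|$.

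A subsequence of $\Theta_j$ therefore converges locally uniformly to a function $\Theta$, where either $\Theta\equiv\infty$, or $\Theta$ is $1$-Lipschitz and
\begin{equation}\label{eq:Theta}
|x|\leq\Theta(x)\leq\Theta(0)+|x| .
\end{equation}
Let $\Omega=\{0<t<\Theta(x)\}$. We have $\Phi(G_j)\subseteq\{t\leq\Theta_j\}$. Conversely, each point of $\Omega$ has a neighborhood that for large $j$ lies in a cone $\mathcal C(\Phi(q_j))$ with $q_j\in G_j$. By Proposition~\ref{prop:iso}(3), this cone is almost filled by $\Phi_*\vol$.

It follows that the densities of $\Phi_*\vol$ and of $\Phi_*(\vol|_{G_j})$ both converge to the indicator function of $\Omega$ in $L^1_{\mathrm{loc}}(\real^{1+n})$. Together with Proposition~\ref{prop:iso}, this gives (1)--(3) of Theorem~\ref{mainthm} along the subsequence, for this set $\Omega$.

\medskip
\textbf{Step 2. The dichotomy.} In the original metric let
\[
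v(\Lambda)=\Lambda^{-n-1}\vol\Phi^{-1}(\{|x|<t<\Lambda\}).
\]
Along a subsequence as in Step 1, and for every $s>0$,
\[
v(s\Lambda_j)\to v_\Omega(s):=s^{-n-1}\,|\Omega\cap\{|x|<t<s\}| .
\]
If $\Theta(0)\geq2s$, then $v_\Omega(s)=c_n$. By \eqref{eq:Theta}, $v_\Omega(s)\leq|B_1|\,\Theta(0)/s$ for all $s$. With $K=8(n+1)$, the inequality $v_\Omega(1)\leq c_n/2$ thus implies $\Theta(0)<2$, and hence $v_\Omega(K)\leq c_n/4$. By compactness, for all sufficiently large $\Lambda$,
\begin{equation}\label{eq:iterate}
v(\Lambda)\leq c_n/2\quad\Longrightarrow\quad v(K\Lambda)\leq c_n/2 .
\end{equation}

Suppose that some subsequential limit differs from $\half$. For that limit $v_\Omega(s)\to0$ as $s\to\infty$. So there are arbitrarily large $\Lambda_*$ with $v(\Lambda_*)\leq c_n/2$. By \eqref{eq:iterate}, $v(K^i\Lambda_*)\leq c_n/2$ for all $i\geq0$.

It follows that every subsequential limit has $v_\Omega(s)\leq c_n/2$ for arbitrarily small $s$. Then $\Theta(0)=0$, and \eqref{eq:Theta} gives $\Omega=\ext$. So either all subsequential limits are $\half$, or all are $\ext$. Since the sequence $\Lambda_j$ was arbitrary, the theorem follows.\qed

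\subsection{Proof of Theorem~\ref{thm:criteria}}

The implication from (3) to (2) is trivial.

\medskip
\textbf{Step 1. (1) implies (3).} By Theorem~\ref{mainthm}(1), we can choose $q_i\in G_{2^{i+2}}\cap G_{2^{i+3}}$ with $\Phi(q_i)=(2^i,0)+o(2^i)$. Both $q_i$ and $q_{i+1}$ lie in $G_{2^{i+3}}$, so $\ell(q_i,q_{i+1})=(1+o(1))2^i$. Let $p=q_{i_0}$ with $i_0$ large. Summing gives $\ell(p,q_i)\geq(1-o(1))2^i$, whereas $\ell(p,q_i)\leq\tau(q_i)=(1+o(1))2^i$.

\medskip
\textbf{Step 2. (2) implies (1).} Suppose that the blow-down is $\ext$. Rescale by $\Lambda_j=\tau(q_j)$, so that $\ell(p,q_j)\geq a$ for some fixed $a>0$. By Lemma~\ref{lem:speed}, $q_j\in P^T$ for a fixed $T$. A fixed point of $E\cap J^-(p)$ tends to the origin after rescaling, and its time separation from $q_j$ is at least $a$.

Let $A$ be large. By Lemma~\ref{lem:degiorgi}, the set $\{\ell(\cdot,q_j)+w-Ar^2>a/2\}$ has measure bounded below. It lies in $\{r^2\leq2/A\}$. By \eqref{eq:base}, the points $x$ with $\ell(x,q_j)\leq a/8$ on the maximizers from this set to $q_j$ have volume bounded below. So one of them, $x_j$, belongs to $G_j$. It satisfies $\ell(y_j,x_j)\geq a/4$ for some $y_j\in E$ with $|y_j|^2\le2/A$.

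Now apply Lemma~\ref{lem:degiorgi} to $x_j$, with $A'=aA/16$. The maximum in that lemma is at least $a/8$. Hence $\ell(\cdot,x_j)\geq a/16-o(1)$ on a subset of $\{r^2\leq2/A'\}$ of measure bounded below.

On the other hand, along a subsequence $\Phi(x_j)\to\xi=(t,y_*)$ with $t\leq1$ and $t\leq|y_*|$. Therefore $f_\xi^2\leq2r$. By Proposition~\ref{prop:iso}(3) we obtain $(a/16)^2\leq2\sqrt{2/A'}$, which is false for large $A$.

\medskip
\textbf{Step 3. Completeness implies (1).} Rescale by any $\Lambda_j\to\infty$, and take $T=7$. By Lemma~\ref{lem:U}(3), $U<s_j:=C/\Lambda_j$ on the lines with foot outside $E'$. By completeness, $P^T\cap\{U\geq s_j\}$ lies in a compact set, namely the image of $[0,T]\times(\overline{E'}\cap\bar B_T)$ under $(s,y)\mapsto\gamma_y(s)$. We choose $O$ in \eqref{eq:O} to contain it.

Define $U^\sharp$ by \eqref{eq:U} with $w+r$ in place of $w$. Like $U$, it is locally Lipschitz and steep. Let $\phi$ be a nonincreasing Lipschitz function of $U^\sharp$ that equals $1$ for $U^\sharp\leq5$ and $0$ for $U^\sharp\geq6$. Let $\zeta$ be a nondecreasing Lipschitz function of $U$ that equals $0$ for $U\leq s_j$ and $1$ for $U\geq2s_j$. Then $\zeta\phi$ has compact support in $P'$.

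Let $\psi$ be a field as in Proposition~\ref{prop:spinors}, and let $Z$ be its current. We have $Z\zeta\geq0$ and $|\Div Z|\leq C|\psi|_V|\nabla\psi|_V$. By \eqref{eq:aligned}, $\psi$ is bounded in $L^2$ on the support of $\zeta\phi$. The divergence theorem for $\zeta\phi Z$, together with \eqref{eq:S1} and \eqref{eq:S3}, gives
\[
\int\zeta\,(-Z\phi)\geq\int_E\phi-o(1).
\]
Since $d\phi$ is causal, \eqref{eq:current} gives $|Z\phi-V\phi|\leq C(e+e^2)(-V\phi)$. The function $\phi$ drops by at most $1$ along each line. So \eqref{eq:aligned} lets us replace $Z$ by $V$:
\begin{equation}\label{eq:flux}
\int_E\int_0^{c(y)}(-\partial_s\phi)\,J\,ds\,d\mu\geq\int_E\phi\,d\mu-o(1).
\end{equation}

The inner integral is at most $\phi(y)$. If $|y|<\frac18$ and $s\leq\frac14$, then $\phi(\gamma_y(s))=1$ by Lemma~\ref{lem:speed}. For such $y$ the inner integral is at most $J(\frac14,y)$, where we set $J=0$ beyond $c(y)$. Thus \eqref{eq:flux} forces $J(\frac14,\cdot)\approx1$ on $B_{1/8}$. Since $J$ is nonincreasing, the blow-down contains $(0,\frac14)\times B_{1/8}$ up to a null set. It is therefore $\half$.\qed

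\subsection{Proof of Corollary~\ref{cor:null}}

Rescale by $\Lambda$. Let $\varepsilon=\varepsilon(\Lambda)\to0$ bound $|U-\tau|$ on $G_\Lambda$ and the errors in Theorem~\ref{mainthm}(3), and put $\eta=\sqrt\varepsilon$. Each step of an admissible chain satisfies
\[
\max\{|\Delta U|,|\Delta y|\}\leq|\Delta\tau|+3\varepsilon\leq(1+3\sqrt\varepsilon)\max\{|\Delta\tau|,\eta\}.
\]
Summing over the chain gives the lower bound.

For the upper bound, let $\xi,\xi'\in\overline{D_1}$ and $a>0$. These points are joined by a polygon with timelike edges, with intermediate vertices in $D_1$, and of null length less than $\max\{|\Delta t|,|\Delta x|\}+a$. These properties persist under small displacements of the vertices. By Theorem~\ref{mainthm}(1), $\Phi(G_\Lambda)$ is asymptotically dense in $D_1$. By Theorem~\ref{mainthm}(3), the polygon then lifts to an admissible chain in $G_\Lambda$ between any two points whose images are near $\xi$ and $\xi'$. Compactness of $\overline{D_1}\times\overline{D_1}$ makes the bound uniform.\qed

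\subsection{Counterexamples}

The following examples show that the second alternative, the exceptional set and the restriction to $N$ are all needed in Theorem~\ref{mainthm}.

\begin{ex}[The blow-down $\ext$ occurs]
Remove the causal future of the point $(1,0)$ from Minkowski space. The result is an isolated system with $\Sigma=\{t=0\}$. Its blow-down is $\ext$, because its rescalings are the regions $\{t<|x|+1/\Lambda\}$.
\end{ex}

\begin{ex}[Theorem~\ref{mainthm} fails without excision]\label{ex:schw}
Consider the four-dimensional Kruskal spacetime of mass $m>0$ with a time-symmetric slice. A static observer satisfies Theorem~\ref{thm:criteria}(2), so the blow-down is $\half$. Fix $p\in N_0$ inside the black hole. Then $\ell(p,\cdot)\leq\pi m$, while $\ell_0(\Phi(p),\cdot)$ is of order $\Lambda$ on a definite fraction of $D_\Lambda$. So $p\notin G_\Lambda$ for large $\Lambda$.

The second exterior region of the Kruskal spacetime is disjoint from $N$ and has a blow-down of its own. Hence $N$ cannot be replaced by $J^+(\Sigma)$.
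\end{ex}

\end{document}
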